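\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Space-Time Quasi-Periodic Potentials]{Bounded Energy and Absolutely Continuous Spectrum for Schr\"odinger Equations With Small Space-Time Quasi-Periodic Potentials}
\author{Claude}
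\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation on $\R^d$, $d\ge1$, with a small analytic potential that is quasi-periodic in both space and time. For Diophantine wave vectors and most temporal frequencies, we prove that solutions with Schwartz data stay bounded in every Sobolev norm, that all solutions spread ballistically, and that the quasi-energy spectrum is purely absolutely continuous. For weak potentials, this settles a problem raised by Krivolapov, Levi, Fishman, Segev, and Wilkinson in 2011.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of a quantum particle in $\R^d$ under a weak potential that depends quasi-periodically on both position and time. The basic example is a finite superposition of traveling waves,
\begin{equation}\label{e.waves}
\sum_{l=1}^m a_l\cos(\theta_l+\omega_l\cdot x+\nu_l t).
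\end{equation}

Let us recall why such potentials are of interest. Energy is not conserved, and a classical particle is pushed by a wave whenever it moves in resonance with it. Overlapping resonances lead to diffusion in momentum \cite{ZC}. This is known as \textit{stochastic acceleration}, and in a random potential the kinetic energy is expected to grow like $t^{2/5}$ \cite{ADLP}. Motivated by experiments in optics, Krivolapov-Levi-Fishman-Segev-Wilkinson \cite{KLFSW} analyzed the classical motion in a superposition of many waves, and they found unbounded momentum diffusion in dimensions $d\ge2$. They left open the behavior of waves, as opposed to classical particles, at very long times, as well as the case of few Fourier components. Here we solve the wave problem for small amplitudes, in every dimension and for any fixed number of components. For most frequencies there is no acceleration at all, and there is no localization in space either.

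We now give the precise setting. Let $\T=\R/2\pi\Z$, let $\omega$ be a real $d\times m$ matrix whose columns are the wave vectors, and let $\nu\in\R^m$, $\theta\in\T^m$. We consider
\begin{equation}\label{e.main}
i\partial_tu=-\Delta u+V(\theta+\omega^\top x+\nu t)\,u,\qquad u(0)=u_0\in L^2(\R^d),
\end{equation}
where $V:\T^m\to\R$ is analytic, with norm
$$
\|V\|_r=\sum_{n\in\Z^m}|\hat V(n)|e^{r|n|}.
$$
For integer vectors, $|n|$ denotes the maximum norm, and we write $\langle\,\cdot\,\rangle=1+|\cdot|$. The role of the Hamiltonian is played by the \textit{quasi-energy operator} (compare \cite{BJL})
$$
\mathbf K=-i\nu\cdot\partial_\theta-\Delta+V(\theta+\omega^\top x)\quad\text{on }L^2(\T^m\times\R^d).
$$

We call $\omega$ \textit{Diophantine} if there are $\kappa,\tau>0$ such that for $1\le k\le d$, $N\ge1$, and all $n_1,\dots,n_k\in\Z^m$ of norm at most $N$,
\begin{equation}\label{e.DC}
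|\omega n_1\wedge\dots\wedge\omega n_k|\ \text{ is either $0$ or at least }\kappa N^{-\tau}.
\end{equation}
This holds for almost every $\omega$ by the Borel-Cantelli Lemma, and for every $\omega$ with algebraic entries by Liouville's inequality. It also holds whenever $\omega\Z^m$ is discrete.

Our main result is the following:

\begin{Theorem}\label{t.main}
Let $d,m\ge1$, $r,W>0$, and let $\omega$ be Diophantine. There are $\varepsilon_0,c>0$ such that if $\|V\|_r\le\varepsilon\le\varepsilon_0$, then the following holds for all $\nu\in(-W,W)^m$ outside a set of measure at most $|\ln\varepsilon|^{-c}$:
\begin{itemize}
\item[(i)] For every $s\ge0$ there is $C_s<\infty$ such that for all Schwartz functions $u_0$,
$$
\sup_{\theta\in\T^m}\,\sup_{t\in\R}\|u(t)\|_{H^s}\le C_s\sup_{\xi}\,\langle\xi\rangle^{s+\frac{d+1}2}|\hat u_0(\xi)|.
$$

\item[(ii)] For every $\theta$ and every normalized $u_0\in L^2(\R^d)$, the distribution of $x/t$ under $|u(x,t)|^2dx$ converges weakly as $t\to\infty$ to a probability measure that vanishes on every affine hyperplane. If $u_0$ is also a Schwartz function, then $\|u(t)\|_{L^\infty}\to0$, and $\inf_{x_0}\||x-x_0|u(t)\|_{L^2}$ lies between two positive multiples of $t$ for large $t$.

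\item[(iii)] The operator $\mathbf K$ has purely absolutely continuous spectrum.
\end{itemize}
\end{Theorem}

By Galilean invariance, we also obtain a result for driven crystals:

\begin{Corollary}\label{c.crystal}
Let $U(x,\phi)$ be real analytic on $\R^d\times\T^{m'}$ and periodic in $x$ with respect to an arbitrary lattice. For small $\varepsilon>0$ and all $\nu'\in(-W,W)^{m'}$ outside a set of measure $O(|\ln\varepsilon|^{-c})$, statements {\rm(i)--(iii)} hold for the potential $\varepsilon U(x,\phi+\nu't)$.
\end{Corollary}

\begin{Remark}
(a) The proof shows that solutions are superpositions of \textit{Floquet-Bloch waves} $e^{i(\xi\cdot x-\lambda t)}\Psi(\theta+\omega^\top x+\nu t)$ with smooth $\Psi$; see Subsection~\ref{ss.sobolev}.

(b) A particle trapped by a moving wave would also travel at a linear rate. Statement (ii) excludes such behavior, since the asymptotic velocity has no atoms.

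(c) The exceptional set depends on $V$ and $\omega$, and $C_s$ also depends on $\nu$. We do not claim that the propagator is uniformly bounded on $H^s$. The theorem says nothing about large potentials, or about a prescribed $\nu$, such as $\nu=0$ or a $\nu$ tied to $\omega$ by a dispersion relation.
\end{Remark}

Let us describe the earlier work. When the potential does not depend on time, the energy is conserved, and the issue is the spectral type. For $d=1$, Eliasson \cite{E92} proved pure absolute continuity for small analytic quasi-periodic potentials, and Zhao \cite{Z} proved ballistic transport. For $d\ge2$, Karpeshina-Parnovski-Shterenberg \cite{KPS1,KPS2} constructed absolutely continuous spectrum and ballistic states at high energy for generic frequencies. Duerinckx-Gloria-Shirley \cite{DGS} treated small coupling over long but finite times.

For time-dependent potentials that do not decay, the closest results concern tori. Bourgain \cite{B99} proved logarithmic upper bounds on Sobolev norms under quasi-periodic driving. Eliasson-Kuksin \cite{EK} proved reducibility, and hence boundedness of Sobolev norms, on $\T^d$ for small potentials and most frequencies. Traveling wave potentials on $\T^2$ are studied in \cite{HLMP}, and general flat tori in \cite{BM}. On $\R^d$, Wang \cite{W} constructed particular space-time quasi-periodic solutions of nonlinear Schr\"odinger equations. To our knowledge, none of (i)--(iii) was known in the setting of Theorem~\ref{t.main}, even for three waves \eqref{e.waves} on the line. Corollary~\ref{c.crystal} is a counterpart of the theorem of Eliasson-Kuksin on the whole space.

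The passage from tori to $\R^d$ meets three difficulties. The momentum transfers $\omega\Z^m$ are typically dense, so the cluster structure of the spectrum of the Laplacian on a torus is lost. The quasi-momentum $\xi$ is a continuous and unbounded parameter, so resonances cannot be avoided by a choice of $\nu$. Finally, (ii) and (iii) depend on how the Floquet exponents vary with $\xi$.

We therefore allow resonances and only show that, for most $\nu$ and all $\xi$, they cannot occur on many widely separated scales at once. The use of resonance-free annuli, obtained by semi-algebraic elimination, is due to Bourgain \cite{B07}; see also \cite{JLS}. Those papers work with a compact torus of phases. Our elimination argument is different: it keeps $\omega$ fixed, uses the curvature of $|\xi|^2$, and ends with a rank computation. The reduction to bounded $\xi$ uses resonant subspaces, which are familiar from periodic operators \cite{P}. Cartan's estimate then enters in the manner of Bourgain-Goldstein-Schlag \cite{BGS}, and shows that the dispersion relation has no flat pieces in any Galilean frame. To conclude, we cover the exceptional energies by few short intervals and bound the weight of each, a strategy used by Avila \cite{A} for the almost Mathieu operator.

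The paper is organized as follows. Section~\ref{sec.2} collects known tools. We construct the resonance-free annuli in Section~\ref{sec.3} and carry out the multi-scale analysis in Section~\ref{sec.4}. Theorem~\ref{t.main} and Corollary~\ref{c.crystal} are proved in Section~\ref{sec.5}. Appendix~\ref{sec.app} contains a lemma on Hermitian matrices.

\section{Preliminaries}\label{sec.2}

We write $\cW=(-W,W)^m$ and $\Lambda_N=\{n\in\Z^m:|n|\le N\}$, and we always assume $\|V\|_r\le1$. Until Section~\ref{sec.5}, constants $C$ depend only on $d,m,\omega,r,W$.

\subsection{The Fiber Operators}

Let $\cF$ be the unitary Fourier transform on $\R^d$. The unitary map $(c_n)\mapsto\sum_ne^{in\cdot(\theta+\omega^\top x)}(\cF^{-1}c_n)(x)$ identifies $\mathbf K$ with $\int^\oplus_{\R^d}K_\xi\,d\xi$, where $K_\xi$ is the self-adjoint operator on $\ell^2(\Z^m)$ given by
$$
(K_\xi\psi)(n)=\big(|\xi+\omega n|^2+\nu\cdot n\big)\psi(n)+\sum_{n'}\hat V(n-n')\psi(n').
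$$
For $z=(\xi,E)\in\R^{d+1}$, put
$$
T_z=K_\xi-E,\qquad h(z)=|\xi|^2-E,\qquad\Omega n=(\omega n,-\nu\cdot n).
$$
Then $T_z$ is multiplication by $h(z+\Omega n)$ plus convolution with $\hat V$. Translation by $n$ conjugates $T_z$ to $T_{z+\Omega n}$; we refer to this as \textit{covariance}.

We denote the compression of $T_z$ to $\ell^2(\Lambda)$ by $T_z|_\Lambda$ and set
$$
D_N(z)=\operatorname{dist}\big(0,\operatorname{spec}(T_z|_{\Lambda_N})\big),\qquad
\sigma_N(z)=\min_{\substack{\operatorname{supp}u\subseteq\Lambda_N\\ \|u\|_{\ell^2}=1}}\|T_zu\|_{\ell^2(\Z^m)}.
$$
Clearly, $\sigma_N\ge D_N$.

\subsection{Spectral Measures and Generalized Eigenfunctions}\label{ss.gen}

Let $\mu^\xi_{n,n'}(S)=\langle\delta_n,1_S(K_\xi)\delta_{n'}\rangle$, and let
$$
q_\xi(n)=|\mu^\xi_{n,0}|(\R)\le1
$$
be the total variation. It is a Borel function of $(\xi,\nu)$. The measure $\varrho=\sum_n\langle n\rangle^{-2m}\mu^\xi_{n,n}$ has mass at most $C$. Let $P_E(n,n')$ be the density of $\mu^\xi_{n,n'}$ with respect to $\varrho$. For $\varrho$-almost every $E$, this kernel is Hermitian and positive semi-definite, and
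\begin{equation}\label{e.gen}
|P_E(n,n')|\le\langle n\rangle^m\langle n'\rangle^m,\qquad(K_\xi-E)P_E(\cdot,n')=0.
\end{equation}
The bound follows from $P_E(n,n)\le\langle n\rangle^{2m}$. The equation follows from $\langle K_\xi\delta_n,1_S(K_\xi)\delta_{n'}\rangle=\int_SE\,d\mu^\xi_{n,n'}$ for bounded $S$.

\subsection{Semi-Algebraic Sets}

A set has \textit{complexity at most} $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. The complexity of a function is that of its graph. The number of variables will always be bounded in terms of $d$ and $m$.

We use quantifier elimination in the following form \cite[Theorem~14.16]{BPR}: a set defined from sets of complexity at most $B$ by a first order formula of bounded length has complexity at most $B^C$. This covers projections, graphs of derivatives, and the set of points near which a function is $C^1$. We also use that a semi-algebraic function is defined and $C^1$ near almost every point of its domain, and that a subset of $\R$ of complexity at most $B$ has at most $B^C$ components.

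\begin{Lemma}\label{l.sa}
{\rm(a)} If a bounded set of pairs $(\nu,\zeta)$ has complexity at most $B$, then it contains the graph of a function $\zeta(\nu)$ of complexity at most $B^C$ defined on its whole projection.

{\rm(b)} If $Z\subseteq\cW$ and $f:Z\to\R$ has complexity at most $B$, then $\int_Z|\nabla f|\le B^C\sup|f|$.

{\rm(c)} The ordered eigenvalues of a Hermitian $M\times M$ matrix, whose entries are polynomials of degree at most two in the parameters, have complexity at most $2M+1$.
\end{Lemma}

\begin{proof}
For (a), choose the coordinates of $\zeta$ one at a time, taking the midpoint of the leftmost component of the set of admissible values. For (b), each level set of $f$ on a coordinate line has at most $B^C$ isolated points, so the claim follows from the one-dimensional area formula. For (c), the characteristic polynomial has only real roots. By Descartes' rule, the signs of its derivatives at $\mu$ therefore determine how many roots are larger than $\mu$ and how many are equal to $\mu$.
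\end{proof}

\subsection{Cartan's Estimate}

The following is \cite[Lecture~11, Theorem~4]{L}.

\begin{Theorem}\label{t.cartan}
Let $f$ be analytic with $|f|\le M$ on $|y-y_0|\le2e\rho$, let $f(y_0)\ne0$, and let $\gamma>0$ be small. Then
$$
\ln\frac{|f(y)|}{|f(y_0)|}\ge-\ln\frac{15e^3}{\gamma}\cdot\ln\frac M{|f(y_0)|}
$$
for all $|y-y_0|\le\rho$ outside disks whose radii sum to at most $\gamma\rho$.
\end{Theorem}

\section{Elimination of Multiple Resonances}\label{sec.3}

For integers $Q$ and $N_0$, define
$$
a=\frac1{10m},\qquad R=(d+1)(d+3)+2,\qquad N_s=N_0^{Q^s},
$$
and the annuli
$$
S_s=\{n\in\Z^m:N_s^a\le|n|\le2N_s\}.
$$
We first choose $Q$ large and then take $N_0$ large. The constants $C$ are independent of both.

\begin{Proposition}\label{p.elim}
For every $s\ge0$ there is a Borel set $\mathcal E_s\subset\cW$ with $\mes\mathcal E_s\le N_s^{-1}$ and the following property. If $\nu\in\cW\setminus\mathcal E_s$, then for every $z\in\R^{d+1}$ there is $i\in\{s+1,\dots,s+R\}$ such that
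$$
D_N(z+\Omega n)\ge N_{s+R}^{-1}\qquad\text{for all }n\in S_i,\ 0\le N\le N_s.
$$
\end{Proposition}

The next lemma says that for most $\nu$, every approximate solution $\zeta$ of a semi-algebraic system can follow $\nu$ at moderate speed.

\begin{Lemma}\label{l.slow}
Let $F:\cW\times(-1,1)^{d+1}\to\R^k$, $k\le d+2$, have complexity at most $B$, and let $\Theta,\eta,\eta'>0$. There is a semi-algebraic set $Z\subseteq\cW$ with
$$
\mes Z\le B^C(\Theta^{-1}+\eta/\eta')
$$
and the following property. Suppose that $\nu\notin Z$, that $F$ is $C^1$ near $(\nu,\zeta)$, and that all components of $F(\nu,\zeta)$ have modulus less than $\eta$. Then there is a $(d+1)\times m$ matrix $G$ such that, at $(\nu,\zeta)$,
\begin{equation}\label{e.slow}
\|G\|\le\Theta,\qquad\|\partial_\nu F+(\partial_\zeta F)G\|\le\eta'.
\end{equation}
\end{Lemma}

\begin{proof}
Consider the points $(\nu,\zeta)$ that satisfy the two conditions on $F$ but admit no such $G$. They form a set of complexity at most $B^C$. Let $Z$ be its projection, let $\zeta(\nu)$ be a selection from Lemma~\ref{l.sa}(a), and put $f(\nu)=F(\nu,\zeta(\nu))$. By Lemma~\ref{l.sa}(b),
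$$
\int_Z\|D\zeta\|\le B^C,\qquad\int_Z\|Df\|\le B^C\eta.
$$
At almost every $\nu\in Z$ we have $Df=\partial_\nu F+(\partial_\zeta F)D\zeta$. Since $G=D\zeta$ violates \eqref{e.slow}, either $\|D\zeta\|>\Theta$ or $\|Df\|>\eta'$. Chebyshev's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.elim}]
\textbf{Step 1: Reduction to bounded $z$.} Suppose that the conclusion fails for some $\nu\in\cW$ and $z$. Then for each $i\in\{s+1,\dots,s+R\}$ there is a cube of radius at most $N_s$, centered in $S_i$, on which $T_z$ has an eigenvalue of modulus less than $N_{s+R}^{-1}$. As $\|V\|_r\le1$, this cube contains a site $n_i$ with $|h(z+\Omega n_i)|\le2$.

Replace $z$ by $z+\Omega n_{s+1}$, write again $z=(\xi,E)$, and put $p_i=n_i-n_{s+1}$ for $i\ge s+2$. The cubes become $p_i+\Delta_i$ with $0\in\Delta_i\subseteq\Lambda_{2N_s}$, and
\begin{equation}\label{e.pi}
|h(z)|\le2,\qquad|h(z+\Omega p_i)|\le2,\qquad\tfrac12N_i^a\le|p_i|\le3N_i.
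\end{equation}
Since
\begin{equation}\label{e.hdiff}
h(z+\Omega n)-h(z)=2\xi\cdot\omega n+|\omega n|^2+\nu\cdot n,
\end{equation}
we get $|\xi\cdot\omega p_i|\le N_i^3$. Thus $\omega p_i$ belongs to
$$
\cH_i=\operatorname{span}\{\omega n:|n|\le3N_i,\ |\xi\cdot\omega n|\le N_i^3\}\subseteq\R^d.
$$
These subspaces increase with $i$. Comparing their dimensions at $i=s+2+k(d+3)$, $0\le k\le d+1$, we find $i_0$ with $s+2\le i_0\le s+R-d-3$ and $\cH_{i_0}=\cH_{i_0+d+3}=:\cH$. Put
$$
I=\{i_0+1,\dots,i_0+d+2\},\qquad i_*=i_0+d+3,\qquad N_*=N_{i_*}.
$$

Split $\xi=\xi^\parallel+\xi^\perp$ with $\xi^\parallel\in\cH$ and $\xi^\perp\perp\cH$. Choose a basis of $\cH$ among the vectors spanning $\cH_{i_0}$. By \eqref{e.DC}, the vectors of the dual basis have length at most $N_{i_0}^C$, so $|\xi^\parallel|\le N_{i_0}^C$. The point $z'=(\xi^\parallel,E-|\xi^\perp|^2)$ satisfies
\begin{equation}\label{e.zprime}
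h(z'+\Omega n)=h(z+\Omega n)\qquad\text{whenever }\omega n\in\cH.
\end{equation}
In particular $|h(z')|\le2$, and so $|z'|<H:=N_{i_0}^{C_1}$ for a constant $C_1$. For large $Q$ and $i\in I$ we have $H\le(\frac12N_i^a)^{1/20}$. By \eqref{e.pi} and \eqref{e.zprime}, $|\xi^\parallel+\omega p_i|^2\le2+H+C|p_i|$, and therefore
\begin{equation}\label{e.curv}
|\omega p_i|\le|p_i|^{2/3},\qquad i\in I.
\end{equation}

Let $i\in I$ and $\Delta_i'=\{n\in\Delta_i:\omega n\in\cH\}$. If $n\in\Delta_i\setminus\Delta_i'$, then $|\xi\cdot\omega n|>N_*^3$, because $\cH=\cH_{i_*}$. Applying \eqref{e.hdiff} at $z+\Omega p_i$, we get $|h(z+\Omega(p_i+n))|\ge N_*^3$. Take a normalized eigenvector of $T_z|_{p_i+\Delta_i}$ whose eigenvalue has modulus less than $N_*^{-1}$. By the eigenvalue equation, its part on these sites has norm at most $2N_*^{-3}$. Deleting that part and using \eqref{e.zprime}, we find that
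\begin{equation}\label{e.reduced}
T_{z'}|_{p_i+\Delta_i'}\text{ has an eigenvalue of modulus less than }\eta:=3N_*^{-1},\quad i\in I.
\end{equation}

\textbf{Step 2: The exceptional set.} We now define $\mathcal E_s$, without reference to a particular $\nu$ or $z$. Fix $i_0\in[s+2,s+R-d-3]$, which determines $I,i_*,N_*,H,\eta$. For $i\in I$, let $\mathfrak F_i$ be the family of all ordered eigenvalues $F(\nu,\zeta)$, $\zeta\in(-1,1)^{d+1}$, of the matrices $T_{H\zeta}|_{p+\Delta'}$, where
\begin{itemize}
\item $\frac12N_i^a\le|p|\le3N_i$ and $|\omega p|\le|p|^{2/3}$,
\item $\Delta'=\{n\in\Delta:\omega n\in\cH'\}$ for a cube $\Delta\subseteq\Lambda_{2N_s}$ containing $0$ and a subspace $\cH'$ spanned by at most $d$ vectors from $\omega\Lambda_{3N_{i_0}}$.
\end{itemize}
This family has at most $N_i^C$ members, each of complexity at most $N_s^C$ by Lemma~\ref{l.sa}(c). Let $\mathsf e_p$ be a coordinate vector in $\R^m$ with $|p\cdot\mathsf e_p|=|p|$. Only the diagonal of the matrix depends on the parameters. By the min-max principle, $F$ is Lipschitz, and wherever it is differentiable,
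\begin{equation}\label{e.der}
|(\partial_\nu F)\mathsf e_p|\ge|p|-2N_s\ge\tfrac12|p|,\qquad
\|\partial_\zeta F\|\le CH(H+|p|^{2/3})\le|p|^{3/4}.
\end{equation}

Let $b=a/(10(d+2))$ and $\eta'=N_*^{-1/2}$. For each $i$ with $i_0+2\le i\le i_*$ and each tuple $(F_{i_0+1},\dots,F_{i-1})$ with $F_k\in\mathfrak F_k$, apply Lemma~\ref{l.slow} with $\Theta=N_i^b$, and put the resulting set $Z$ into $\mathcal E_s$. For a given $i$, these sets have total measure at most $N_{i-1}^CN_i^{-b}$. We also put into $\mathcal E_s$ the null set of those $\nu$ for which some $F\in\bigcup_i\mathfrak F_i$ fails to be $C^1$ near $(\nu,\zeta)$ for a set of $\zeta$ of positive measure. Summing over $i$ and $i_0$, we obtain $\mes\mathcal E_s\le N_s^{-1}$ if $Q$ is large.

\textbf{Step 3: A rank computation.} Suppose that the $\nu$ from Step~1 is not in $\mathcal E_s$. By \eqref{e.curv} and \eqref{e.reduced}, there are $F_i\in\mathfrak F_i$, associated with $p_i$, such that the open set $\{\zeta:|F_i(\nu,\zeta)|<\eta\text{ for all }i\in I\}$ is non-empty. Choose $\zeta$ in this set so that all $F_i$ are $C^1$ near $(\nu,\zeta)$. Lemma~\ref{l.slow} provides matrices $G_i$, $i_0+2\le i\le i_*$, with
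$$
\|G_i\|\le N_i^b,\qquad\|\partial_\nu F_k+(\partial_\zeta F_k)G_i\|\le\eta'\quad\text{for }k\in I,\ k<i.
$$
Put $G_{i_0+1}=0$, and for $k,i\in I$ let
$$
w_i=(G_{i_*}-G_i)\mathsf e_{p_i}\in\R^{d+1},\qquad M_{ki}=(\partial_\zeta F_k)w_i.
$$
All entries satisfy $|M_{ki}|\le N_*^{2b}$. For $k<i$ we have $|M_{ki}|\le2\eta'$. On the diagonal, \eqref{e.der} gives
$$
|M_{ii}|\ge\tfrac12|p_i|-\eta'-|p_i|^{3/4}N_i^b\ge1.
$$
Every term of $\det M$ other than the diagonal one contains an entry with $k<i$. Hence
$$
|\det M|\ge1-CN_*^{-\frac12+2b(d+1)}>0.
$$
But the $d+2$ vectors $w_i\in\R^{d+1}$ are linearly dependent, so $\det M=0$. This contradiction proves the proposition.
\end{proof}

\section{Quantitative Regularity Estimates}\label{sec.4}

We group the scales into blocks of length $R$. For $j\ge0$, let
$$
\ell_j=N_{jR+1},\qquad L_j=N_{jR+R},\qquad\eta_j=\exp(-\ell_j^{1/2}),\qquad A_j=\exp(3L_j^{1/2}).
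$$
Given $\|V\|_r\le\varepsilon$, let $N_0$ be the largest integer for which $\varepsilon\le\eta_1^2$. For small $\varepsilon$ we have $N_0\ge|\ln\varepsilon|^c$ with $c=Q^{-R-1}$. The set
$$
\cG_0=\cW\setminus\bigcup_{j\ge2}\mathcal E_{jR}
$$
then satisfies
\begin{equation}\label{e.G0}
\mes(\cW\setminus\cG_0)\le N_0^{-1}\le|\ln\varepsilon|^{-c}.
\end{equation}

Write $\|u\|_{(L)}=\sup_ne^{-|n|/L}|u(n)|$. We say that $z$ is \textit{$j$-resonant} if $D_N(z)<\eta_j$ for some $0\le N\le L_j$. We say that $z$ is \textit{$j$-regular} if
\begin{equation}\label{e.reg}
|u(0)|\le\eta_j\|u\|_{(L_j)}+A_j\|T_zu\|_{(L_j)}
\end{equation}
for every polynomially bounded $u$ on $\Z^m$. By a \textit{line} we mean a map $z(y)=z_0+y(\bfe,\beta)$, $y\in\R$, with a unit vector $\bfe\in\R^d$ and $\beta\in\R$.

\begin{Proposition}\label{p.msa}
If $\varepsilon$ is small enough, then for all $\nu\in\cG_0$ and $j\ge0$:

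{\rm(a)} Every $z$ that is not $j$-resonant is $j$-regular.

{\rm(b)} On every line, $z(y)$ is $j$-regular for all $y$ outside a set of measure at most $\gamma_j:=\exp(-\ell_j^{1/5})$.
\end{Proposition}

We need two lemmas. The first is a maximum principle.

\begin{Lemma}\label{l.max}
Suppose that $z+\Omega n$ is $j$-regular for all $n\in X\subseteq\Z^m$. Let $\chi:\Z^m\to\R$ be $1$-Lipschitz, and let $u$ be polynomially bounded with $e^{\chi/L_j}u$ bounded. Then
$$
\sup e^{\chi/L_j}|u|\le\max\Big\{\sup_{\Z^m\setminus X}e^{\chi/L_j}|u|,\ 2A_j\sup e^{\chi/L_j}|T_zu|\Big\}.
$$
In particular, if $X$ is finite and $u$ is supported in $X$, then
\begin{equation}\label{e.supp}
\|u\|_{\ell^2}\le2A_j|X|^{1/2}\|T_zu\|_{\ell^2}.
\end{equation}
\end{Lemma}

\begin{proof}
By covariance, \eqref{e.reg} holds with the origin replaced by any $n\in X$. Multiply it by $e^{\chi(n)/L_j}$ and use $\chi(n)-|n-n'|\le\chi(n')$. This gives
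$$
e^{\chi(n)/L_j}|u(n)|\le\tfrac12\sup e^{\chi/L_j}|u|+A_j\sup e^{\chi/L_j}|T_zu|,\qquad n\in X,
$$
which implies the first claim. For the second, take $\chi=0$.
\end{proof}

\begin{Lemma}\label{l.ann}
Let $j\ge2$, $jR<i\le jR+R$, and $N=N_i$. If $z+\Omega n$ is $(j-2)$-regular for all $n\in S_i$, and if $\sigma_N(z)\ge\exp(-N^{1/2})$, then $z$ is $j$-regular.
\end{Lemma}

\begin{proof}
Put $L=L_{j-2}$ and $\Lambda=\Lambda_N$. We have $1/r\le L\le N^{1/4}$ and $A_{j-2}\le\exp(N^{1/2})$. Let $u$ be polynomially bounded, and set
$$
U=\|u\|_{(N)},\quad F=\|T_zu\|_{(N)},\quad\chi(n)=-\big||n|-N\big|,\quad G=\sup e^{\chi/L}|u|.
$$
Then $|u|\le eUe^{-\chi/N}$ and $|T_zu|\le eFe^{-\chi/N}$. Since $\chi\le-N/2$ outside $S_i$, Lemma~\ref{l.max} gives
$$
G\le e^{1-N/(4L)}U+2eA_{j-2}F.
$$
If exactly one of $n,n'$ lies in $\Lambda$, then $|\chi(n)|+|\chi(n')|\le|n-n'|$. Therefore
$$
\big|([T_z,1_\Lambda]u)(n)\big|\le\|V\|_r\,e^{\chi(n)/L}G.
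$$
It follows that
$$
e^{-N^{1/2}}|u(0)|\le\|T_z(1_\Lambda u)\|_{\ell^2}\le CN^m(F+G).
$$
Hence $|u(0)|\le e^{-N^{1/2}}U+e^{3N^{1/2}}F$. As $\ell_j\le N\le L_j$, this implies \eqref{e.reg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.msa}]
We argue by induction on $j$.

\textbf{The cases $j=0,1$.} If $D_0(z)=|h(z)+\hat V(0)|\ge\eta_j$, then
$$
|u(0)|\le\eta_j^{-1}\big(\varepsilon\|u\|_{(L_j)}+|(T_zu)(0)|\big).
$$
Since $\varepsilon\le\eta_j^2$, the point $z$ is $j$-regular, and (a) follows. On a line, $h(z(y))+\hat V(0)$ is a monic quadratic polynomial. Its modulus is less than $\eta_j$ on a set of measure at most $3\eta_j^{1/2}\le\gamma_j$, which gives (b).

\textbf{Statement (a) for $j\ge2$.} We have $\eta_{j-2}\le L_j^{-1}$. Apply Proposition~\ref{p.elim} with $s=jR$, and then (a) for $j-2$. For every $z$ we obtain $i$ with $jR<i\le jR+R$ such that
\begin{equation}\label{e.free}
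z+\Omega n\text{ is $(j-2)$-regular for all }n\in S_i.
\end{equation}
If $z$ is not $j$-resonant, then $\sigma_{N_i}(z)\ge\eta_j\ge\exp(-N_i^{1/2})$, and Lemma~\ref{l.ann} applies.

\textbf{Statement (b) for $j\ge2$.} Fix a line and $i$ with $jR<i\le jR+R$. Put $N=N_i$, $\Lambda=\Lambda_N$, and let $Y$ be the set of $y$ for which $z(y)$ satisfies \eqref{e.free}. As $i$ varies, these $R$ sets cover $\R$. By Lemma~\ref{l.ann}, it suffices to show that
$$
Y'=\{y\in Y:\sigma_N(z(y))<\exp(-N^{1/2})\}
$$
has outer measure at most $\exp(-N^{1/4})$.

After a translation of $y$, we have
$$
h(z(y)+\Omega n)=y^2+2y\,\bfe\cdot\omega n+c_n
$$
with constants $c_n$. On each of the two half-lines $|y|\ge CN$, all eigenvalues of $T_{z(y)}|_\Lambda$ are thus monotone with speed at least one. Since $D_N\le\sigma_N$, the part of $Y'$ in these half-lines has measure at most $4|\Lambda|\exp(-N^{1/2})$.

Now let $y_1\in Y$ with $|y_1|\le CN$. Regard $T(y)=T_{z(y)}$ as a map from $\ell^2(\Lambda)$ to $\ell^2(\Z^m)$, polynomial in $y\in\mathbb C$. Put
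$$
\delta=(2A_{j-2}|\Lambda|^{1/2})^{-1},\qquad\rho=\delta N^{-m-2},\qquad k=|\Lambda\setminus S_i|\le CN^{1/10}.
$$
By \eqref{e.free} and \eqref{e.supp}, at most $k$ singular values of $T(y_1)$ are less than $\delta$. Define
$$
J=\big(T(y_1)^*T(y_1)+\delta^2\big)^{-1/2},\qquad\Gamma(y)=J\,T(\bar y)^*\,T(y)\,J.
$$
The matrix $\Gamma(y)$ is analytic in $y$. For real $y$ it has eigenvalues $0\le g_1(y)\le g_2(y)\le\cdots$. We have $g_l(y_1)\le1$ for all $l$, and $g_l(y_1)\ge\frac12$ for $l>k$.

On the disk $|y-y_1|\le20\rho$ we have $\|T(y)-T(y_1)\|\le CN\rho$. Since $\|J\|\le\delta^{-1}$ and $\|T(y_1)J\|\le1$,
$$
\|\Gamma(y)-\Gamma(y_1)\|\le CN^{-m-1}\le\frac1{10|\Lambda|}.
$$
Let $f(y)=\det\Gamma(y)/\prod_{l>k}g_l(y_1)$. By Weyl's inequality for singular values, $|f|\le2^{k+1}$ on the disk, and for real $y$ in the disk,
\begin{equation}\label{e.fg}
\tfrac12g_1(y)^k\le f(y)\le2^kg_1(y).
\end{equation}
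For such $y$, the number $g_1(y)$ is the minimum of $\|T(y)u\|^2/(\|T(y_1)u\|^2+\delta^2)$ over unit vectors $u$. As $\|T(y)-T(y_1)\|\le\delta\le1$,
\begin{equation}\label{e.gs}
\tfrac15\min\{\sigma_N(z(y))^2,1\}\le g_1(y)\le\delta^{-2}\sigma_N(z(y))^2.
\end{equation}

Next we find a point at which $f$ is not too small. Since $\ell_{j-1}=L_{j-2}^Q$ and $N\le L_{j-2}^{Q^{2R}}$, we have
$$
|\Lambda|\gamma_{j-1}<\exp(-4L_{j-2}^{1/2})\le\rho.
$$
Apply (b) for $j-1$ to the lines $z(y)+\Omega n$, $n\in\Lambda$. We get a real $y_2$ with $|y_2-y_1|\le\rho$ at which all these points are $(j-1)$-regular. By \eqref{e.supp} and $N\ge L_{j-1}^Q$, we have $\sigma_N(z(y_2))\ge\exp(-N^{1/10})$. Thus $\ln f(y_2)\ge-CN^{1/5}$ by \eqref{e.fg} and \eqref{e.gs}.

Apply Theorem~\ref{t.cartan} with center $y_2$, radius $2\rho$, and $\gamma=\exp(-2N^{1/4})$. It gives $\ln f\ge-CN^{9/20}$ on $[y_1-\rho,y_1+\rho]$, outside a set of measure at most $4\gamma\rho$. On the other hand, at points of $Y'$ in this interval, \eqref{e.fg} and \eqref{e.gs} give $\ln f\le-N^{1/2}$. So these points lie in the exceptional set.

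Finally, $Y\cap[-CN,CN]$ is covered by at most $CN/\rho$ such intervals. Hence the outer measure of $Y'$ is at most
$$
CN\gamma+4|\Lambda|\exp(-N^{1/2})\le\exp(-N^{1/4}),
$$
as required.
\end{proof}

\section{Proof of the Main Theorem}\label{sec.5}

We first use Proposition~\ref{p.msa}(a) to diagonalize the fibers, and Proposition~\ref{p.msa}(b) to study the group velocities. The three statements of Theorem~\ref{t.main} are then derived in turn. From now on, constants may depend on $V$ and on other objects that have been fixed.

\subsection{Localization in the Fibers}

The next argument is modeled on the derivation of dynamical localization from multi-scale analysis \cite{GK}, with $\nu$ as the random variable.

\begin{Proposition}\label{p.loc}
There is $\alpha\in(0,1)$ such that for almost every $\nu\in\cG_0$,
\begin{equation}\label{e.loc}
\int_{\R^d}\langle\xi\rangle^{-d-1}\sum_ne^{|n|^\alpha}q_\xi(n)\,d\xi<\infty.
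\end{equation}
\end{Proposition}

\begin{proof}
Fix $\xi$ and $n$ with $|n|\ge4L_0$. Choose $j$ with $4L_j\le|n|<4L_{j+1}$, so that $\ell_j\ge(|n|/4)^{Q^{-2R}}$.

Let $\mathcal B$ be the set of $\nu\in\cW$ for which, for some $E$, both $z=(\xi,E)$ and $z+\Omega n$ are $j$-resonant. For such $\nu$, an eigenvalue of $K_\xi|_{\Lambda_N}$ lies within $2\eta_j$ of an eigenvalue of $K_\xi|_{n+\Lambda_{N'}}$, for some $N,N'\le L_j$. Choose $l$ with $|n_l|=|n|$. The difference of two such ordered eigenvalues is monotone in $\nu_l$, with speed at least $|n|-2L_j\ge1$. Hence
$$
\mes\mathcal B\le CL_j^{2m+2}\eta_j.
$$

Let $\nu\in\cG_0\setminus\mathcal B$. For every $E$, one of $z$ and $z+\Omega n$ is $j$-regular. In the first case, apply \eqref{e.reg} to $P_E(\cdot,n)$ at the origin. In the second case, apply it to $P_E(\cdot,0)$ at the site $n$. Either way, \eqref{e.gen} gives $|P_E(n,0)|\le C|n|^{2m}\eta_j$ for $\varrho$-almost every $E$, and so $q_\xi(n)\le C|n|^{2m}\eta_j$.

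Since always $q_\xi(n)\le1$, we conclude that for a small $\alpha>0$,
$$
\int_{\cG_0}q_\xi(n)\,d\nu\le Ce^{-2|n|^\alpha}\qquad\text{for all }\xi\text{ and }n.
$$
The claim follows from Fubini's Theorem.
\end{proof}

Let $\cG$ be the set of $\nu\in\cG_0$ satisfying \eqref{e.loc}. By \eqref{e.G0}, it remains to prove (i)--(iii) for a fixed $\nu\in\cG$.

\subsection{Bloch Branches and Their Group Velocities}

A \textit{branch} consists of a compact set $X\subset\R^d$ and continuous maps $\xi\mapsto\lambda(\xi)\in\R$ and $\xi\mapsto\psi_\xi\in\ell^2(\Z^m)$ on $X$, such that
$$
K_\xi\psi_\xi=\lambda(\xi)\psi_\xi,\qquad\|\psi_\xi\|=1,\qquad\psi_\xi(0)>0,\qquad\sup_{\xi,n}e^{|n|^\alpha}|\psi_\xi(n)|<\infty.
$$
Its \textit{group velocity} is the continuous function
$$
v(\xi)=2\sum_n(\xi+\omega n)|\psi_\xi(n)|^2.
$$

\begin{Lemma}\label{l.branches}
There are countably many branches $(X_l,\lambda_l,\psi^l)$ such that for almost every $\xi$ and all $n$,
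\begin{equation}\label{e.expand}
\mu^\xi_{n,0}=\sum_{l:\,\xi\in X_l}\psi^l_\xi(0)\psi^l_\xi(n)\,\delta_{\lambda_l(\xi)},\qquad
q_\xi(n)=\sum_{l:\,\xi\in X_l}\psi^l_\xi(0)|\psi^l_\xi(n)|.
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{e.loc}, $\sup_ne^{|n|^\alpha}q_\xi(n)$ is finite for almost every $\xi$. Since $|\langle\delta_n,e^{-itK_\xi}\delta_0\rangle|\le q_\xi(n)$, the orbit of $\delta_0$ is then precompact. By the RAGE Theorem $\mu^\xi_{0,0}$ is pure point, and hence so is $\mu^\xi_{n,0}\ll\mu^\xi_{0,0}$.

The set $\{(\xi,\lambda):\mu^\xi_{0,0}(\{\lambda\})>0\}$ is Borel with countable sections. By the Lusin-Novikov Theorem it is a countable disjoint union of Borel graphs. On each graph, let $\psi_\xi$ be the normalization of $1_{\{\lambda(\xi)\}}(K_\xi)\delta_0$. Then $\psi_\xi(0)>0$ and $\mu^\xi_{n,0}(\{\lambda(\xi)\})=\psi_\xi(0)\psi_\xi(n)$, so $|\psi_\xi(n)|\le q_\xi(n)/\psi_\xi(0)$. By Lusin's Theorem, the domain of each graph splits, up to a null set, into countably many disjoint compact sets on which we have a branch.
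\end{proof}

\begin{Proposition}\label{p.vel}
For every branch, $\lambda$ extends to a $C^1$ function on $\R^d$ with $\nabla\lambda=v$ on $X$. Moreover, for every unit vector $\bfe$ and every $\beta\in\R$,
\begin{equation}\label{e.nonflat}
\mes\{\xi\in X:\bfe\cdot v(\xi)=\beta\}=0.
\end{equation}
\end{Proposition}

\begin{proof}
For $\xi,\xi'\in X$, the eigenvalue equations give
$$
(\lambda(\xi')-\lambda(\xi))\langle\psi_\xi,\psi_{\xi'}\rangle=(\xi'-\xi)\cdot\sum_n(\xi+\xi'+2\omega n)\overline{\psi_\xi(n)}\psi_{\xi'}(n).
$$
Thus $\lambda(\xi')-\lambda(\xi)=v(\xi)\cdot(\xi'-\xi)+o(|\xi'-\xi|)$ uniformly on $X$. Whitney's extension theorem yields the first claim.

For the second, fix $\xi_0$. By Fubini's Theorem, it suffices to show that the compact set
$$
Y=\{y\in\R:\xi_0+y\bfe\in X,\ \bfe\cdot v(\xi_0+y\bfe)=\beta\}
$$
is null. Put $g(y)=\lambda(\xi_0+y\bfe)-\beta y$. For large $j$, let
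$$
N=\lceil L_j^{1/\alpha}\rceil,\qquad\epsilon=\exp(-N^\alpha/2).
$$
We can write
$$
K_{\xi_0+y\bfe}|_{\Lambda_N}-\beta y=y^2+A+yB,\qquad B=\operatorname{diag}\big(2\bfe\cdot(\xi_0+\omega n)-\beta\big),
$$
with a Hermitian matrix $A$. Let $f_k(y)$ be the ordered eigenvalues of $y^2+A+yB$. For $y\in Y$, the normalized restriction $\phi$ of $\psi_{\xi_0+y\bfe}$ to $\Lambda_N$ satisfies
$$
\|(y^2+A+yB-g(y))\phi\|\le\epsilon,\qquad|2y+\langle\phi,B\phi\rangle|\le\epsilon.
$$
By Lemma~\ref{l.FH}, for all $y\in Y$ outside a set of measure $N^C\epsilon^{1/3}$ there is $k$ with
\begin{equation}\label{e.crit}
|g(y)-f_k(y)|\le2\epsilon,\qquad|f_k'(y)|\le N^C\epsilon^{1/3}.
\end{equation}

Fix a bounded interval containing $Y$. Consider the values that $f_k$ takes at the points of this interval where the second inequality in \eqref{e.crit} holds. They form a set of measure at most $N^C\epsilon^{1/3}$. By Lemma~\ref{l.sa}(c) and quantifier elimination, this set has at most $N^C$ components. Hence there are at most $N^C$ numbers $E_l$ such that \eqref{e.crit} implies $|g(y)-E_l|\le\epsilon^{1/4}$ for some $l$.

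Suppose that $y\in Y$ satisfies the last inequality, and consider the line $z(y)=(\xi_0+y\bfe,E_l+\beta y)$. For $\psi=\psi_{\xi_0+y\bfe}$ we have $T_{z(y)}\psi=(g(y)-E_l)\psi$. If $z(y)$ were $j$-regular, we would get
$$
\psi(0)\le\eta_j+A_j\epsilon^{1/4}\le\eta_j+\exp(3L_j^{1/2}-L_j/8).
$$
This is impossible for large $j$, because $\psi_\xi(0)$ is bounded away from zero on $X$. Proposition~\ref{p.msa}(b) now gives
$$
\mes Y\le N^C(\epsilon^{1/3}+\gamma_j).
$$
Since $N$ is bounded by a fixed power of $\ell_j$, the right side tends to zero as $j\to\infty$.
\end{proof}

\subsection{Boundedness of Sobolev Norms}\label{ss.sobolev}

For a branch and $g\in L^2(X)$, define the \textit{packet}
\begin{equation}\label{e.packet}
w[g](x,t)=\sum_ne^{in\cdot(\theta+\omega^\top x+\nu t)}\,\cF^{-1}\big[e^{-it\lambda(\xi)}\psi_\xi(n)g(\xi)\big](x).
\end{equation}
This series and its time derivative converge in every $H^s$, uniformly in $t$ and $\theta$. In the $n$-th term, $i\partial_t$ acts as multiplication by $\lambda-\nu\cdot n$, and $-\Delta$ acts as multiplication by $|\xi+\omega n|^2$. Multiplication by the potential convolves the coefficients with $\hat V$. So the eigenvalue equation shows that $w[g]$ solves the differential equation in \eqref{e.main}.

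Let $u_0$ be a Schwartz function, and let $w_l$ be the packet on the $l$-th branch with $g(\xi)=\psi^l_\xi(0)\hat u_0(\xi)$. For every finite set $\mathcal L$ of indices,
\begin{equation}\label{e.sum}
\Big\|\sum_{l\in\mathcal L}w_l(t)\Big\|_{H^s}\le C_s\sum_n\langle n\rangle^s\Big\|\langle\xi\rangle^s\hat u_0\sum_{l\in\mathcal L}1_{X_l}\psi^l_\xi(0)|\psi^l_\xi(n)|\Big\|_{L^2}.
\end{equation}
By \eqref{e.expand}, the inner sum is at most $q_\xi(n)$. By \eqref{e.loc} and $q_\xi(n)\le1$,
$$
\|\langle\xi\rangle^s\hat u_0\,q_\xi(n)\|_{L^2}\le Ce^{-|n|^\alpha/2}\sup_\xi\,\langle\xi\rangle^{s+\frac{d+1}2}|\hat u_0(\xi)|.
$$
By dominated convergence, $\sum_lw_l$ converges in $H^s$, uniformly in $t$ and $\theta$. Since $\mu^\xi_{n,0}(\R)=\delta_{n,0}$, its value at $t=0$ is $u_0$. Thus $u=\sum_lw_l$, and \eqref{e.sum} proves (i).

\subsection{The Asymptotic Velocity}

Fix $\theta$. By the previous subsection and unitarity of the evolution, every $L^2$ solution is a limit of finite sums of packets, in $L^2$ and uniformly in $t$.

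Fix a branch, let $G\in L^2(X)$, and put $f_t=\cF^{-1}[e^{-it\lambda}G]$. For $k\in\R^d$, multiplication by $e^{ik\cdot x/t}$ translates the Fourier transform by $k/t$. Since $\lambda$ is $C^1$, we have $t(\lambda(\xi)-\lambda(\xi-k/t))\to k\cdot v(\xi)$ on $X$. Hence
\begin{equation}\label{e.vel}
\big\|e^{ik\cdot x/t}f_t-\cF^{-1}[e^{-it\lambda}e^{ik\cdot v}G]\big\|_{L^2}\to0\qquad\text{as }t\to\infty.
\end{equation}
Applying this to each term of \eqref{e.packet}, we get $e^{ik\cdot x/t}w[g](t)-w[e^{ik\cdot v}g](t)\to0$ in $L^2$.

The inner product of two solutions does not depend on $t$. So if $u$ is a finite sum of packets, then $\langle u(t),e^{ik\cdot x/t}u(t)\rangle$ converges to a continuous function of $k$. By uniform approximation, the same is true for every solution. By L\'evy's continuity theorem, the distribution of $x/t$ converges weakly to a probability measure $\mathfrak v$.

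By \eqref{e.vel}, the distribution of $x/t$ under $|f_t|^2dx$ converges to the image of $|G|^2d\xi$ under $v$. In view of \eqref{e.nonflat}, for all $\bfe$ and $\beta$,
$$
\lim_{\delta\to0}\,\limsup_{t\to\infty}\big\|1_{\{|\bfe\cdot x/t-\beta|<\delta\}}f_t\big\|_{L^2}=0.
$$
This property is preserved by factors of modulus one, by finite sums, and by limits that are uniform in $t$. It therefore holds with $u(t)$ in place of $f_t$, and so $\mathfrak v$ vanishes on every affine hyperplane.

Now let $u_0$ be a Schwartz function. Since $\mathfrak v$ has no atoms,
$$
\sup_{x_0}\int_{|x-x_0|\le1}|u(x,t)|^2dx\to0.
$$
By (i), $u(t)$ is uniformly Lipschitz, and hence $\|u(t)\|_{L^\infty}\to0$. Next, $\mathfrak v$ gives positive weight to two open balls at positive distance from each other. This implies $\liminf_{t\to\infty}t^{-1}\inf_{x_0}\||x-x_0|u(t)\|_{L^2}>0$. The matching upper bound follows from (i) and the standard inequality
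$$
\||x|u(t)\|_{L^2}\le\||x|u_0\|_{L^2}+2\int_0^t\|\nabla u(t')\|_{L^2}\,dt'.
$$
This proves (ii).

\subsection{Absolute Continuity}

Let $S\subset\R$ be a Borel set of measure zero. By Proposition~\ref{p.vel}, $\lambda_l$ is $C^1$ and $\nabla\lambda_l\ne0$ almost everywhere on $X_l$. Thus $X_l\cap\lambda_l^{-1}(S)$ is null for every $l$. By \eqref{e.expand}, $\mu^\xi_{0,0}(S)=0$ for almost every $\xi$. By covariance,
$$
\mu^\xi_{n,n}(S)=\mu^{\xi+\omega n}_{0,0}(S-\nu\cdot n)=0
$$
for almost every $\xi$ and all $n$. So $1_S(K_\xi)=0$ almost everywhere, that is, $1_S(\mathbf K)=0$. This proves (iii) and completes the proof of Theorem~\ref{t.main}.

\subsection{Driven Crystals}

\begin{proof}[Proof of Corollary~\ref{c.crystal}]
The derivation of (i)--(iii) used only two properties of $\nu$, namely \eqref{e.loc} and the validity of \eqref{e.nonflat} for all branches. Displaying the frequency as a superscript, we have for $w\in\R^d$
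$$
K_\xi^{\nu+\omega^\top w}=K^\nu_{\xi+w/2}-w\cdot\xi-\tfrac14|w|^2.
$$
Thus replacing $\nu$ by $\nu+\omega^\top w$ translates $q_\xi(n)$ and the branches in $\xi$, and changes the group velocities by a constant. Both properties are preserved, so (i)--(iii) hold for all $\nu\in\cG+\omega^\top\R^d$.

Take $m=d+m'$. Let the first $d$ columns of $\omega$ be a basis of the dual lattice, and let the other columns vanish. Then $\omega$ is Diophantine, and the potential has the form in \eqref{e.main} with $\nu=(0,\nu')$ and $\|V\|_r=O(\varepsilon)$ for some $r>0$. Moreover, $\omega^\top\R^d=\R^d\times\{0\}$. So it suffices that $(\nu'',\nu')\in\cG$ for some $\nu''$. By Fubini's Theorem, this holds outside a set of $\nu'$ of measure $O(|\ln\varepsilon|^{-c})$.

For $\nu=(0,\nu')$, the operator $\mathbf K$ is a direct integral, over the first $d$ phases, of spatial translates of $-i\nu'\cdot\partial_\phi-\Delta+\varepsilon U$. Hence the latter operator on $L^2(\T^{m'}\times\R^d)$ has purely absolutely continuous spectrum as well.
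\end{proof}

\appendix

\section{An Approximate Feynman-Hellmann Formula}\label{sec.app}

The following lemma requires no lower bound on the spacing of the eigenvalues.

\begin{Lemma}\label{l.FH}
Let $A,B$ be Hermitian $M\times M$ matrices, let $\mu_1(y)\le\dots\le\mu_M(y)$ be the eigenvalues of $A+yB$, and let $0<\epsilon<1$. For all $y\in\R$ outside a set of measure at most $2M^2\|B\|\epsilon^{1/3}$, the following holds. If $\|\phi\|=1$, $\lambda\in\R$, and $\|(A+yB-\lambda)\phi\|\le\epsilon$, then for some $k$,
$$
|\lambda-\mu_k(y)|\le2\epsilon,\qquad|\langle\phi,B\phi\rangle-\mu_k'(y)|\le10M\epsilon^{1/3}.
$$
\end{Lemma}

\begin{proof}
By Ky Fan's principle, $\Sigma_l(y)=\mu_1(y)+\dots+\mu_l(y)$ is the minimum of $\tr\Pi(A+yB)$ over orthogonal projections $\Pi$ of rank $l$. So $\Sigma_l$ is concave, with Lipschitz constant at most $M\|B\|$. Let $\delta=\epsilon^{2/3}$ and
$$
d_l^+(y)=\frac{\Sigma_l(y+\delta)-\Sigma_l(y)}\delta,\qquad d_l^-(y)=\frac{\Sigma_l(y)-\Sigma_l(y-\delta)}\delta.
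$$
Then $d_l^+\le d_l^-$ and $\int_\R(d_l^--d_l^+)\,dy\le2M\|B\|\delta$. Hence, outside a set of the stated measure, every $\Sigma_l$ is differentiable and $d_l^--d_l^+\le\epsilon^{1/3}$. Fix such a $y$.

Let $H=A+yB$, let $P$ be the projection onto $\phi$, and put
$$
\tilde H=\lambda P+(1-P)H(1-P).
$$
Then $\tilde H\phi=\lambda\phi$ and $\|\tilde H-H\|\le2\epsilon$. Let $\phi$ be the $k$-th vector of an ordered eigenbasis of $\tilde H$. Then $|\lambda-\mu_k(y)|\le2\epsilon$.

The projection $\Pi_l$ onto the first $l$ vectors of this basis satisfies $\tr\Pi_lH\le\Sigma_l(y)+4M\epsilon$. Therefore
$$
\Sigma_l(y\pm\delta)\le\Sigma_l(y)+4M\epsilon\pm\delta\tr\Pi_lB,
$$
which means
$$
d_l^+-4M\epsilon^{1/3}\le\tr\Pi_lB\le d_l^-+4M\epsilon^{1/3}.
$$
Since also $d_l^+\le\Sigma_l'(y)\le d_l^-$, we get $|\tr\Pi_lB-\Sigma_l'(y)|\le5M\epsilon^{1/3}$. Subtracting the cases $l=k$ and $l=k-1$ finishes the proof.
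\end{proof}

\end{document}
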